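# Hirota equations for the Gromov–Witten theory of every orbifold curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the total descendant potential of every smooth projective effective orbifold curve satisfies an explicit system of Hirota bilinear equations in all of its variables. The genus and the number of orbifold points are arbitrary. The bilinear operator is an operator-valued theta function of the root lattice of a star-shaped quiver with loops. One of the equations is a Toda equation valid for every curve. Together with the divisor equation, it determines all invariants from those of degree zero.

## 1. Introduction

The Gromov–Witten potential of $\mathbb P^1$ is a tau-function of the extended Toda hierarchy [Ge, OP1, DZ]. Milanov [M1, M2] put this in Hirota form: a bilinear expression in the potential, built from vertex operators, is polynomial in a spectral parameter $\lambda$. Which other targets satisfy such equations? The question has been open even in dimension one; see the introductions of [MST, CM, M3]. Writing $\chi$ for the orbifold Euler characteristic, the best previous results are as follows.

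| Target | $\chi$ | Hirota equations |
|---|---|---|
| $\mathbb P^1_{a,b}$ | $>0$ | in all variables (Milanov–Tseng [MT]; see also [CL]) |
| $\mathbb P^1_{n,2,2}$ | $>0$ | in all variables (Cheng–Milanov [CM]) |
| all Fano orbifold lines | $>0$ | with descendants of $1$ as parameters (Milanov–Shen–Tseng [MST]) |
| $\mathbb P^1_{3,3,3},\ \mathbb P^1_{2,4,4},\ \mathbb P^1_{2,3,6}$ | $0$ | with descendants of $1$ as parameters (Milanov, 2026 [M3]) |

These proofs use semisimplicity of quantum cohomology and a positive semidefinite root lattice. For the elliptic curve, Buryak [B] found a governing hierarchy in evolutionary form. To my knowledge, no Hirota equations were known for any curve with $\chi<0$ or with positive genus.

We construct Hirota equations for all these targets.

* **Theorem 1** gives Hirota equations for every orbifold curve. Descendants of $1$ and of the odd classes are dynamical variables. The new cases include all hyperbolic orbifold lines, where the lattice is indefinite, and all curves of positive genus, where quantum cohomology is not semisimple. They also include $\mathbb P^1_{2,2,2,2}$ and the extended flows for the Fano lines of type $E$ and the elliptic lines.
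* **Theorem 2** extracts a single Toda equation that computes the whole theory from degree zero.

The bilinear operator depends on a second parameter $p$ and describes the double cover of a line branched at $\lambda\pm2p$. By degeneration, the potential is a sum over partitions. Our operator turns the product of two such sums into a trace from the double cover, and this trace has no poles.

The state $\theta$ below is modelled on the operator product of two branch-point twist fields in conformal field theory [Z, DFMS]. The twisted Wick formula is used as in [BM]. We do not construct a Lax form or classify all solutions.

## 2. Statement of the results

### 2.1. The potential

Let $X$ be an orbifold curve whose coarse space $C$ is smooth and projective of genus $h$. Let the isotropy groups have orders $a_1,\dots,a_r$ at $r$ distinct points and be trivial elsewhere. We allow $a_j=1$. By adding such points we arrange that
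$$r\ge1,\qquad \kappa:=2-2h-r\neq0 .$$
Put $a_0=1$, $\kappa_0=\kappa$, and $\kappa_j=1$ for $j\ge1$. Then $\chi=\sum_{j=0}^r\kappa_j/a_j$.

As in [OP2], let $t^0_l,\ t^1_l,\ s^i_l,\ \bar s^i_l$ be the variables of the $l$-th descendants of $1$, of the point class, and of a symplectic basis $\alpha_i\in H^{1,0}$, $\beta_i\in H^{0,1}$. Let $t^{j,q}_l$, for $0<q<a_j$, correspond to the twisted sector of age $q/a_j$. Dual sectors pair to $1/a_j$.

Let $\mathcal D$ be the total descendant potential, with Novikov variable $Q$. We set the genus parameter to $1$, since the dimension constraint determines the genus. By the string equation, the coefficients of $\mathcal D$ in the other variables are polynomials in $t^0_0$. So the series $\mathcal D^{[n]}$ obtained by $t^0_0\mapsto t^0_0+n$ is defined.

Write $H_l=1+\frac12+\dots+\frac1l$ and $(c)_l=c(c+1)\cdots(c+l-1)$. Put
$$f(z)=\sum_{l\ge0} f_lz^l=\sum_{l\ge0} t^0_l\frac{z^l}{l!},\qquad s^i(z)=\sum_{l\ge0} s^i_l\frac{z^l}{l!},\qquad \bar s^i(z)=\sum_{l\ge0}\bar s^i_l\frac{z^l}{l!},$$
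$$\xi_l=\frac{t^1_{l-1}}{l!}-\chi H_lf_l\quad(l\ge1),\qquad T_{j,\,a_jl+q}=\frac{t^{j,q}_l}{a_j\,(q/a_j)_{l+1}} .$$
Introduce redundant variables $T_{j,a_jl}$, for $0\le j\le r$ and $l\ge1$, by substituting $\xi_l=\sum_jT_{j,a_jl}$. Let
$$V_j=\prod_{n\in\mathbb Z}\mathbb C[[T_{j,1},T_{j,2},\dots]]\,|n\rangle ,$$
and call $n$ the *charge*. The tau-function is
$$\tau(f,s,\bar s)=\sum_{n\in\mathbb Z}Q^{n^2/2}\,\mathcal D^{[n]}\;|n\rangle\otimes\dots\otimes|n\rangle .$$
It takes values in the completed product $V_0\otimes\dots\otimes V_r$.

### 2.2. The bilinear operator

Fix $j$, and write $a=a_j$ and $T_l=T_{j,l}$. On $V_j$ we have the free field
$$\Phi(\zeta)=\sum_{l\ge1}T_l\zeta^l+\kappa_j\Big(n\log\zeta-\sum_{l\ge1}\frac{\zeta^{-l}}{l}\frac{\partial}{\partial T_l}\Big).$$
Primes and double primes refer to the two factors of $V_j\otimes V_j$. Let $\mathsf e$ change the charges $(n',n'')$ to $(n'+1,n''-1)$. Let $\zeta_1(w),\dots,\zeta_a(w)$ be the roots of $\zeta^a=\lambda+w$, as power series in $w$.

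Take generic series $\phi'_i(w)=\sum_{l\ge0}\phi'_{i,l}w^l$ and $\phi''_i(w)$, for $1\le i\le a$, and put $\phi_i=\phi'_i-\phi''_i$. A *state* of charge $(k_i)\in\mathbb Z^a$ is $\exp(\sum k_i\phi_{i,0})$ times a polynomial in the $\phi'_{i,l},\phi''_{i,l}$ with $l\ge1$. Define
$$W^{ii}(w,\tilde w)=\log\frac{\zeta_i(w)-\zeta_i(\tilde w)}{w-\tilde w},$$
$$W^{ii'}(w,\tilde w)=W^{i'i}(\tilde w,w)=\log\big(\zeta_i(w)-\zeta_{i'}(\tilde w)\big)\qquad(i<i').$$
Using their Taylor coefficients, put
$$\mathsf W=\frac{\kappa_j}2\sum W^{ii'}_{ll'}\Big(\frac{\partial^2}{\partial\phi'_{i,l}\partial\phi'_{i',l'}}+\frac{\partial^2}{\partial\phi''_{i,l}\partial\phi''_{i',l'}}\Big).$$
The vertex operator of a state $P$ is
$$Y(P)=\mathsf e^{\sum k_i}\;{:}\,(e^{\mathsf W}P)\big|_{\phi'_i(w)=\Phi'(\zeta_i(w)),\ \phi''_i(w)=\Phi''(\zeta_i(w))}\,{:}$$
where normal ordering puts derivatives on the right. Branches of logarithms do not matter. The constant terms of $W$ contribute the factor
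$$\prod_{i<i'}(\zeta_i-\zeta_{i'})^{2\kappa_jk_ik_{i'}}\prod_i(d\zeta_i/dw)^{\kappa_jk_i^2}\Big|_{w=0}.\tag{1}$$

For a series $\phi(w)$, define $\hat\phi_m$ by
$$\phi\big(p(y+y^{-1})\big)=\hat\phi_0+\sum_{m\ge1}\hat\phi_m(y^m+y^{-m}).$$
The central object of the paper is
$$\theta(\phi)=\sum_{k\in\mathbb Z}\theta_k,\qquad \theta_k=p^{\kappa_jk^2}\exp\Big(k\hat\phi_0+\frac1{2\kappa_j}\sum_{m\ge1}m\,\hat\phi_m^2\Big).\tag{2}$$
Put $\Theta^{(j)}=Y\big(\theta(\phi_1)\cdots\theta(\phi_a)\big)$. Let $\Theta^{(j)}_k$ be the part containing $\mathsf e^k$; it is a Laurent series in $p$. Finally, put
$$\Theta=\sum_{k_0,\dots,k_r\in\mathbb Z}(-1)^{(1-h)k_0}\;\Theta^{(0)}_{k_0}\otimes\dots\otimes\Theta^{(r)}_{k_r}.$$

### 2.3. The Hirota equations

Let
$$R=\sqrt{(z-\lambda)^2-4p^2}=z-\lambda+O(p^2).$$
Let $g(z)$ be a generic even power series, and let $\gamma^i(z),\bar\gamma^i(z)$ be generic odd ones. Here even and odd refer to the parity of the coefficients. Set
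$$f',f''=f\pm gR,\qquad \bar s',\bar s''=\bar s\pm\bar\gamma R,\qquad s',s''=s\pm\gamma/R .\tag{3}$$
Functions of $R$ are always expanded first in $p$. As arguments of $\tau$, they are then expanded at $z=0$. Consider
$$\mathcal H=\Theta\big(\tau(f',s',\bar s')\otimes\tau(f'',s'',\bar s'')\big).$$
Fix the charges, the powers of $Q$ and $p$, and a monomial in the remaining variables other than $\lambda$. Only finitely many $(k_0,\dots,k_r)$ contribute to this coefficient, which is a formal Laurent series in $\lambda^{-1}$. We call such an expression *regular* if all these coefficients are polynomials in $\lambda$.

**Theorem 1.** *For every orbifold curve $X$, the expression $\mathcal H$ is regular.*

The system is invariant under simultaneous translation of the two sets of variables. It therefore consists of bilinear differential-difference equations with constant coefficients.

The charges of states form the lattice $\mathbb Z\oplus\mathbb Z^{a_1}\oplus\dots\oplus\mathbb Z^{a_r}$, with norm $\kappa k_0^2+\sum k_{j,i}^2$. Each charge component of $\mathcal H$ is a sum over one coset of the sublattice
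$$\Gamma=\Big\{\sum_i k_{j,i}=k_0\ \text{ for all } j\ge1\Big\}.$$
This is the root lattice of the star with arms of lengths $a_j-1$ and with $h$ loops at the centre. For $\mathbb P^1_{2,3,7}$ it is $E_{10}$. The coefficient of $p^N$ involves the vectors of norm at most $N$. When $\chi\le0$ there can be infinitely many, and the sum converges $Q$-adically.

For $X=\mathbb P^1$ and $r=1$, take the coefficient of $p$ in a component with $k_1=k_0+1$. It has two terms, and it is the equation of [M1]. The operator-valued vertex operator of [M1] is replaced by the substitution (3), which at $p=0$ says that $f'(\lambda)=f''(\lambda)$.

### 2.4. The Toda equation of a curve

Let $D_{j,l}$ be the Hirota derivative in $T_{j,l}$, and give it weight $l/a_j$. On shifts of $\mathcal D$, each $D_{j,a_jl}$ equals the Hirota derivative $D_l$ in $\xi_l$.

**Theorem 2.** *There are explicit polynomials $P_k(D)$, homogeneous of weight $2-\chi k^2$, such that*
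$$\frac{\partial^2\log\mathcal D}{(\partial t^1_0)^2}=-\sum_{k\ne0}(-1)^{(1-h)k}\,Q^{k^2}\,\frac{P_k(D)\,\mathcal D^{[-k]}\cdot\mathcal D^{[k]}}{\mathcal D^2}.\tag{4}$$
*This equation and the divisor equation determine $\mathcal D$ from $\mathcal D|_{Q=0}$. If $X$ has no orbifold points, $P_k$ is the coefficient of $p^0\lambda^{-2}$ in*
$$p^{\chi k^2+2k}\exp\Big((\chi k+1)\hat\phi_0+\frac\chi2\sum_{m\ge1}m\hat\phi_m^2\Big),\tag{5}$$
*where $\phi(w)=-2k\log(\lambda+w)-\sum_{l\ge1}(\lambda+w)^{-l}D_l/l$.*

For $\mathbb P^1$, equation (4) is the usual Toda equation, with right side $Q\,\mathcal D^{[1]}\mathcal D^{[-1]}/\mathcal D^2$. For an elliptic curve it becomes
$$\sum_{k\in\mathbb Z}Q^{k^2}(D_1^2-2kD_2)\,\mathcal D^{[k]}\cdot\mathcal D^{[-k]}=0.\tag{6}$$

## 3. Properties of the operator

Throughout, $\operatorname{Res}$ denotes the coefficient of the power $-1$. We write
$$w=z-\lambda=p(y+y^{-1}),\qquad R=p(y-y^{-1}),\qquad y=\frac{w+R}{2p}.$$
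Let $\mathcal R=\mathbb C[\lambda,p,z,R]$, and let $*$ be its involution $R\mapsto-R$, that is, $y\mapsto y^{-1}$. We use the following trace property repeatedly:
$$\varphi\in R^{-1}\mathcal R\quad\Longrightarrow\quad\varphi+\varphi^*\in\mathbb C[\lambda,p,z].\tag{7}$$
It remains true after inverting $p$ or $z$ on both sides. We also use
$$\phi(\tilde w)=\log(w-\tilde w)\quad\Longrightarrow\quad\hat\phi_0=\log(py),\qquad\hat\phi_m=-y^{-m}/m.\tag{8}$$
This follows from $w-p(\tilde y+\tilde y^{-1})=py(1-\tilde y/y)(1-1/(\tilde yy))$.

Fix $j$. With sums over the roots of $\zeta^a=z$, define fields on $V_j$ by
$$J(z)=\sum_\zeta\partial_z\Phi(\zeta),\qquad L(z)=\frac1{2\kappa_j}\sum_\zeta{:}(\partial_z\Phi(\zeta))^2{:}+\frac{a^2-1}{24az^2}.$$
If $\kappa_j=1$, define also, on $V_j\otimes V_j$,
$$E(z),\,F(z)=\sum_\zeta\frac{d\zeta}{dz}\,\mathsf e^{\pm1}\,{:}e^{\pm(\Phi'(\zeta)-\Phi''(\zeta))}{:}\,.$$

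These fields have counterparts acting on states. Put
$$\mathsf j'_i(w)=\partial_w\phi'_i(w)+\kappa_j\sum_{l\ge0}w^{-l-1}\frac{\partial}{\partial\phi'_{i,l}},\qquad J'=\sum_i\mathsf j'_i,\qquad L'=\frac1{2\kappa_j}\sum_i{:}(\mathsf j'_i)^2{:}\,,$$
and similarly with double primes. The $i$-th summand of $E(w)$ or $F(w)$ adds $\pm\log(w-\tilde w)$ to $\phi'_i(\tilde w)$, subtracts it from $\phi''_i(\tilde w)$, and then multiplies by $e^{\pm\phi_i(w)}$.

Let $\mathsf A$ be one of $J',J'',L',L'',E,F$. Let $v(z)$ be rational with poles only at $0,\lambda,\infty$. Write $\mathsf A[v]_0$ and $\mathsf A[v]_\infty$ for $\operatorname{Res}_z v(z)\mathsf A(z)$, with $v$ expanded at $0$ and at $\infty$ respectively. On states put $\mathsf A[v]_\lambda=\operatorname{Res}_wv(\lambda+w)\mathsf A(w)$.

**Lemma 3.** $\ \mathsf A[v]_\infty Y(P)-Y(P)\,\mathsf A[v]_0=Y(\mathsf A[v]_\lambda P)$.

For fixed charges, both sides map $\mathbb C[[T]]((\lambda^{-1}))$ to $\mathbb C((\lambda^{-1/a}))[[T]]$. The operator $\mathsf A[v]_0$ acts on the first space and $\mathsf A[v]_\infty$ on the second.

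*Proof.* The contraction of $\Phi(\zeta)$ with $\Phi(\tilde\zeta)$ is $\kappa_j\log(1-\tilde\zeta/\zeta)$. Moving $\mathsf e^k$ to the left through $\Phi'(\zeta)$ or $\Phi''(\zeta)$ adds $\pm\kappa_jk\log\zeta$.

By Wick's theorem, $\mathsf A(z)Y(P)$ and $Y(P)\mathsf A(z)$ are therefore expansions of one expression. In it, each $\Phi(\zeta)$ in $\mathsf A$ is contracted with the corresponding $\phi'_i(\tilde w)$ or $\phi''_i(\tilde w)$ in $e^{\mathsf W}P$ through $\kappa_j\log(\zeta-\zeta_i(\tilde w))$. The first product is the expansion for large $\zeta$, and the second for small $\zeta$. The sign of $\zeta-\zeta_i$ is irrelevant, because the logarithm is either differentiated or exponentiated with an even coefficient. After summation over $\zeta$, the matrix coefficients between monomials in $T$ are rational in $z$, with poles only at $0,\lambda,\infty$.

Now expand at $z=\lambda+w$, where $\zeta$ runs over the $\zeta_i(w)$. The contraction becomes
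$$\kappa_j\big(\delta_{ii'}\log(w-\tilde w)+W^{ii'}(w,\tilde w)\big).$$
The first summand is the contraction in the definition of $\mathsf A(w)$ on states. The second is produced by commuting $e^{\mathsf W}$ through $\mathsf A(w)$. This commutation also produces the self-contractions
$$e^{W^{ii}(w,w)}=\frac{d\zeta_i}{dw},\qquad \tfrac12\partial_w\partial_{\tilde w}W^{ii}\big|_{\tilde w=w}=\frac{a^2-1}{24a^2z^2},$$
which were included in the definitions of $E$, $F$ and $L$. So the expansion at $\lambda$ is $Y(\mathsf A(w)P)$. The residue theorem gives the identity. ∎

Every $v\in\mathcal R$ can be written as $v=v_0+v_1w+Rv_2$, with $v_0,v_1\in\mathbb C[\lambda,p]$ and $v_2\in\mathcal R$. Put
$$\mathsf d_v=v_0\partial_\lambda+v_1p\partial_p,\qquad J\{v\}=J'[v]+J''[v^*],\qquad L\{v\}=L'[v]+L''[v^*].$$

**Proposition 4.**

(a) *Suppose $\kappa_j=1$. Put $K=E+F$ and $\ell=\frac14\log\frac{w+2p}{w-2p}=\operatorname{artanh}(y^{-1})$. Then*
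$$\Theta^{(j)}=\exp(K[\ell]_\infty)\exp(-K[\ell]_0).$$

(b) *For $v\in\mathcal R[z^{-1}]$ we have $J\{v\}_\infty\Theta^{(j)}_k=\Theta^{(j)}_kJ\{v\}_0$.*

(c) *For $v\in\mathcal R$ there is $c\in\mathbb C[\lambda,p]$, independent of $k$, such that*
$$L\{v\}_\infty\Theta^{(j)}_k-\Theta^{(j)}_kL\{v\}_0=(\mathsf d_v+c)\,\Theta^{(j)}_k.$$

*Proof.* By Lemma 3 it suffices to compute on states. We do this for one factor $\theta(\phi_i)$ and drop the index $i$.

(a) Put $\Xi=\sum_m\hat\phi_m(y^m-y^{-m})$. Formulas (2) and (8) give
$$E(w)\theta_{k-1}=\frac p{R^2}\,y^{2k}e^{\Xi}\theta_k,\qquad F(w)\theta_{k+1}=\frac p{R^2}\,y^{-2k}e^{-\Xi}\theta_k.$$
Hence
$$K(w)\theta=\frac{2p}{R^2}\,\theta+p\sum_k\Big(\frac{y^ke^{\Xi/2}-y^{-k}e^{-\Xi/2}}R\Big)^2\theta_k.$$
By (7) the last sum has no negative powers of $w$. Also $2p/R^2=-2\,d\ell/dw$. Write $\ell=\sum_{m\ge1}\ell_mw^{-m}$ and $K_m=\operatorname{Res}w^mK(w)$. We obtain $K_0\theta=0$ and $K_m\theta=2m\ell_m\theta$ for $m\ge1$.

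The states depending only on $\phi$ form the basic representation of $\widehat{\mathfrak{sl}}_2$, with currents $E$, $F$ and a Cartan current [FK]. In particular $[K_m,K_{m'}]=2m\delta_{m,-m'}$. So $\exp(-K[\ell]_\lambda)\theta$ is killed by all $K_m$ with $m\ge0$.

The group $SL_2$ fixes the state $1$ and conjugates $K$ to the Cartan current. The joint kernel of the non-negative modes of the Cartan current is $\mathbb C\cdot1$, so the same holds for $K$. Comparing constant terms gives $\theta=\exp(K[\ell]_\lambda)1$. Now apply Lemma 3 repeatedly, starting from $Y(1)=\mathrm{id}$.

(b) Differentiating (8), and using $dy/y=dw/R$, gives
$$\mathsf j'(w)\theta_k=\varpi\,\theta_k,\qquad\mathsf j''(w)\theta_k=\varpi^*\theta_k,$$
$$\varpi=\frac1R\Big(\kappa_jk+\sum_{m\ge1}m(\hat\phi'_my^m-\hat\phi''_my^{-m})\Big).$$
By (7), $v\varpi+v^*\varpi^*$ has no pole at $w=0$. Thus $J\{v\}_\lambda\theta_k=0$.

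(c) The same computation, with the second derivative of the quadratic exponent in (2), gives
$$L'(w)\theta_k=\Big(\frac{\varpi^2}{2\kappa_j}+\frac{p^2}{2R^4}\Big)\theta_k,$$
and the conjugate formula for $L''$. Suppose $v\in R\mathcal R$. Then $v\varpi^2+(v\varpi^2)^*$ has no pole, by (7). So $L\{v\}_\lambda$ acts by the scalar $\operatorname{Res}_w(v+v^*)p^2/(2R^4)$, which lies in $\mathbb C[\lambda,p]$.

It remains to treat $v=1$ and $v=w$. The operator $L\{1\}_\lambda$ generates translation of the argument of $\phi'$ and $\phi''$. Since $\zeta_i$ depends only on $\lambda+w$, the map $Y$ turns it into $\partial_\lambda$. The operator $L\{w\}_\lambda$ is the grading in which $\phi'_l,\phi''_l$ have weight $l$ and $e^{k\phi_0}$ has weight $\kappa_jk^2$. By (2) it acts on $\theta_k$ as $p\partial_p$. ∎

## 4. Input from Gromov–Witten theory

A *Maya diagram* of charge $n$ is a set $S=\{\mu_i-i+\frac12+n: i\ge1\}$, where $\mu$ is a partition. Put $d_S=\dim\mu/|\mu|!$, and define $\pi_l(S)$ by
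$$\sum_{x\in S}e^{xt}=\frac1t+\sum_{l\ge0}\pi_l(S)\frac{t^l}{l!}.$$
Then $\pi_0=n$ and $\pi_1=|\mu|+\frac{n^2}2-\frac1{24}$. Adding a point $x$ to $S$ adds $x^l$ to $\pi_l$. For a series $\varphi=\sum\varphi_lz^l$ write $\langle\varphi,S\rangle=\sum\varphi_l\pi_l(S)$. Put $\xi(z)=\sum\xi_lz^l$ and $\eta=\sum_is^i\bar s^i$.

### 4.1. The results we use

The Virasoro operators of $X$ [OP2, JT] have the form
$$\mathcal L_k=\mathcal V_k+\chi\mathcal B_k+\sum_{j\ge1}\mathcal T_{j,k}\qquad(k\ge-1).$$
In the original variables, $\mathcal V_k$ is a first-order operator in the untwisted variables. The operator $\mathcal B_k$ involves only multiplication by the $t^0_l$ and differentiation in the $t^1_l$. The operator $\mathcal T_{j,k}$ is the part of $\operatorname{Res}z^{k+1}L(z)$ on $V_j$ built from the $T_{j,l}$ with $a_j\nmid l$, together with the constant term.

In our variables, with $v=z^{k+1}$,
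$$\mathcal V_k+\chi\mathcal B_k=\delta_v+\operatorname{Res}\,v\Big(\xi_z\mathsf D+\frac\chi2\mathsf D^2+\frac\eta z\Big),\qquad\mathsf D=\frac fz+\sum_{l\ge1}z^{-l-1}\frac\partial{\partial\xi_l}.\tag{9}$$
Here $\delta_v$ is the vector field
$$\delta_vf=v(f_z-1),\qquad\delta_v\bar s=v\bar s_z,\qquad\delta_vs=(vs)_z.$$
Only the harmonic numbers need checking in (9). The operator of [OP2] moves $f_{k+l}$ by $l(f_l-\delta_{l1})$. It moves $t^1_{k+l-1}/(k+l)!$ by
$$l\,t^1_{l-1}/l!+\chi(f_l-\delta_{l1})\big(1+l(H_{k+l}-H_l)\big).$$
Hence it moves $\xi_{k+l}$ by $l\xi_l+\chi f_l$, as in (9).

We use the degeneration formula [Li, AF] and the following two results.

**(A) Smooth relative curves** [OP1; OP2, Theorems 1–3]. Let $Z_d[\nu^1,\dots,\nu^r]$ be the degree $d$ disconnected potential of $C$ relative to $r$ points. It is annihilated by $\mathcal V_k+\kappa\mathcal B_k$ for all $k\ge-1$. At $f=0$,
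$$Z_d[\nu^1,\dots,\nu^r]=\sum_{|\mu|=d}Z_\mu\prod_{j=1}^r\frac{\chi^\mu_{\nu^j}}{\mathfrak z(\nu^j)},\qquad Z_\mu=d_S^{\,\kappa}\,e^{\langle\xi+\eta,S\rangle}.\tag{10}$$
Here $S$ is the diagram of $\mu$ with charge $0$, $\chi^\mu_\nu$ is the symmetric group character, and $\mathfrak z(\nu)$ is the order of the centralizer.

**(B) One orbifold point.** The line $\mathbb P^1_a$ has semisimple quantum cohomology [MT]. By Teleman's theorem [T] its potential is given by Givental's formula, so it satisfies the Virasoro constraints [Gi]. It also satisfies the Hirota equation of Milanov and Tseng [MT]. We need that equation only at $f=0$. Taking $r=1$ and $\kappa=1$, it says that
$$\big(E^{(1)}(\lambda)-F^{(0)}(\lambda)\big)(\tau\otimes\tau)\quad\text{is regular.}\tag{11}$$

In the notation of [MT], with $(k,m)=(a,1)$, the two terms of (11) are the sums with coefficients $c^a_\infty=d\zeta/d\lambda$ and $c^b_\infty=-Q\lambda^{-2}$. Our redundant variables multiply both terms by the regular factor $\exp\sum_l(T'_{1,al}-T''_{1,al})\lambda^l$.

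### 4.2. Consequences

Put $\mathbf L=\sum_jL^{(j)}$ and $\mathbf J=\sum_jJ^{(j)}/a_j$, where the superscript indicates the space $V_j$. Virasoro constraints for orbifold curves are the subject of [H+]. We include a short deduction of the form we need.

**Proposition 5.** (a) *We have*
$$\tau(0,s,\bar s)=\sum_SQ^{\pi_1(S)+1/24}\,e^{\langle\eta,S\rangle}\;\tau^0_S\otimes\dots\otimes\tau^r_S,$$
*summed over all Maya diagrams. Here*
$$\tau^0_S=d_S^{\,\kappa}\exp\Big(\sum_lT_{0,l}\pi_l(S)\Big)\,|\pi_0(S)\rangle.$$
*For $j\ge1$, the vector $\tau^j_S\in V_j$ has charge $\pi_0(S)$ and depends only on $a_j$ and $S$.*

(b) *For every polynomial $v(z)$,*
$$\Big(\delta_v+\mathbf L[v]_0+\mathbf J[vf/z]_0+\operatorname{Res}\,v\Big(\frac{\chi f^2}{2z^2}+\frac\eta z\Big)\Big)\tau=0.\tag{12}$$

*Proof.* Each constraint in (A) is $-\partial/\partial f_{k+1}$ plus terms that do not lower the degree in $f$. So the constraints determine a solution linearly from its value at $f=0$. The character table is invertible. Hence the first formula in (10) holds for all $f$, with each $Z_\mu$ a solution of the constraints.

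Degenerate $X$ to $C$ with a line $\mathbb P^1_{a_j}$ attached at the $j$-th point, for each $j\ge1$. Keep the point class and the odd classes on $C$. The degeneration formula gives
$$\mathcal D=\sum_\mu Q^{|\mu|}Z_\mu\prod_{j\ge1}Z^{a_j}_\mu,\qquad Z^a_\mu=\sum_\nu\chi^\mu_\nu\,Z^{\mathbb P^1_a}[\nu].$$
Here $Z^{\mathbb P^1_a}[\nu]$ is the potential relative to one ordinary point, as a function of $f$ and the twisted variables only.

When $f$ is a constant $t$, the string equation gives $Z_\mu=d_S^{\,\kappa}e^{\langle\xi+\eta,S+t\rangle}$. Indeed, $\pi_0(S+t)=t$ and $\partial_t\pi_l(S+t)=l\pi_{l-1}(S+t)$ for $l\ge1$. This proves (a), where for $S$ of charge $n$ we put
$$\tau^j_S=Z^{a_j}_\mu\big|_{f=n}\,\exp\Big(\sum_lT_{j,a_jl}\pi_l(S)\Big)|n\rangle.$$

For (b), write the constraints as equations for $\log Z_\mu$. Induction on the degree in $f$ gives
$$\log Z_\mu=\sum_lc_{l,\mu}(f)\,t^1_l+(\text{terms independent of }t^1).$$
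At each step $\mathcal B_k$ contributes only to the second summand, so $c_{l,\mu}$ is independent of $h$ and $r$. Thus $\mathcal B_kZ_\mu=b_{k,\mu}(f)Z_\mu$, with $b_{k,\mu}$ independent of $h$ and $r$. Since $\chi=\kappa+\sum_{j\ge1}1/a_j$,
$$\mathcal L_k\mathcal D=\sum_\mu Q^{|\mu|}Z_\mu\sum_{j\ge1}U^{a_j}_\mu\prod_{i\ne j}Z^{a_i}_\mu,$$
$$U^{a_j}_\mu=\Big(\delta_{z^{k+1}}+\frac{b_{k,\mu}}{a_j}+\mathcal T_{j,k}\Big)Z^{a_j}_\mu.$$
For $X=\mathbb P^1_a$ the left side vanishes by (B). The $U^a_\mu$ do not depend on $t^1$. The $Z_\mu$ are units times exponentials of linear forms in $t^1$, and these forms are distinct already at $f=0$. Therefore every $U^a_\mu$ vanishes, and $\mathcal L_k\mathcal D=0$ for every $X$.

Finally, put $\mathsf D_n=n/z+\sum_l z^{-l-1}\partial/\partial\xi_l$. On the charge $n$ component of $\tau$ we have $\mathbf J=\xi_z+\chi\mathsf D_n$. The untwisted part of $\mathbf L$ is $\xi_z\mathsf D_n+\frac\chi2\mathsf D_n^2$, up to non-negative powers of $z$. Replacing $f$ by $f+n$ in (9) turns $\mathsf D$ into $\mathsf D_n+f/z$, which gives (12). ∎

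We group pairs of Maya diagrams $(S',S'')$ according to their intersection $A$ and their finite symmetric difference $B$. A pair in such a group is given by a sign vector $\sigma\in\{\pm1\}^B$, with $\sigma_x=1$ if $x\in S'$. Write $\tau^j_\sigma=\tau^j_{S'}\otimes\tau^j_{S''}$. Let $\sigma^x$ be $\sigma$ with the sign at $x$ changed, and put
$$\varepsilon_x=(-1)^{\#\{x'\in B\,:\,x'>x\}}.$$
The sum $\pi_1(S')+\pi_1(S'')$ does not depend on $\sigma$. Frobenius' formula expresses $d_S$ as a Vandermonde product divided by a product of factorials. It shows that
$$d_{S'}d_{S''}=c_{A,B}\prod_{\substack{x<x'\text{ in }B\\ \sigma_x=\sigma_{x'}}}(x'-x),\tag{13}$$
where $c_{A,B}\neq0$ does not depend on $\sigma$.

**Lemma 6.** *For $j\ge1$ and $l\ge0$,*
$$K[z^l]_0\,\tau^j_\sigma=\sum_{x\in B}\varepsilon_xx^l\,\tau^j_{\sigma^x}.$$

*Proof.* By Proposition 5(a) we may take $X=\mathbb P^1_a$ and $j=r=\kappa=1$. Write $T(z)=\sum_l T_{0,l}z^l$. Then
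$$F^{(0)}(z)\tau^0_\sigma=e^{T''(z)-T'(z)}\prod_{x\in B}(z-x)^{-\sigma_x}\;\mathsf e^{-1}\tau^0_\sigma,$$
expanded at $z=\infty$. The poles are at the points $x$ with $\sigma_x=1$. For such $x$, the ratio of the values of (13) at $\sigma$ and $\sigma^x$ is $\prod_{x'\ne x}|x-x'|^{\sigma_{x'}}$. Taking residues gives
$$F^{(0)}[z^l]_0\,\tau^0_\sigma=\sum_{\sigma_x=1}\varepsilon_xx^l\,\tau^0_{\sigma^x}.$$
Insert this and Proposition 5(a) into (11). The vectors $\tau^0_{S'}\otimes\tau^0_{S''}$ are linearly independent, and finitely many occur at each power of $Q$. Comparing their coefficients gives
$$E^{(1)}[z^l]_0\,\tau^1_\sigma=\sum_{\sigma_x=-1}\varepsilon_xx^l\,\tau^1_{\sigma^x}.$$
Exchanging the two tensor factors gives the corresponding formula for $F^{(1)}$. Add the two formulas. ∎

## 5. Proof of Theorem 1 when $f=g=0$

Fix $A$, $B$ and a charge component of $\mathcal H$. We show that the sum over $\sigma\in\{\pm1\}^B$ is regular. This suffices, since finitely many pairs $(A,B)$ occur at each power of $Q$.

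Let $b=|B|$, and let $b_\pm$ be the numbers of signs $\pm1$ in $\sigma$. Let $y_x$ be the value of $y$ at $z=x$, and put
$$u_x=y_x^{\sigma_x},\qquad\rho_x=(1-y_x^{-2})^{-1/2},\qquad N_\sigma=\prod_{x\in B}\rho_x\prod_{\sigma_x=-1}\Big(-\frac{\varepsilon_x}{y_x}\Big).$$
Thus $\sigma$ chooses a point $u_x$ of the double cover above each $x\in B$. Directly from the definition,
$$N_\sigma^2=(-1)^{b_-}\prod_{x\in B}\frac{u_x}{u_x-u_x^{-1}}.\tag{14}$$

Consider functions of $\sigma$ whose values are series in $T$ and the odd variables. Call such a function *good* if each coefficient is a Laurent polynomial in the $u_x$ over $\mathbb C[\lambda]((p))$, the polynomial being the same for all $\sigma$. Products of good functions are good.

**Lemma 7.** *For every $j$, each charge component of $\Theta^{(j)}\tau^j_\sigma$ is $N_\sigma^{\kappa_j}$ times a good function.*

*Proof for $j\ge1$.* At $z=x$ we have $\cosh\ell=\rho_x$ and $\sinh\ell=\rho_x/y_x$. Sign changes at different points are commuting involutions. So Lemma 6 gives
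$$e^{-K[\ell]_0}\tau^j_\sigma=\prod_x\rho_x\sum_{\tilde\sigma}\prod_{\tilde\sigma_x\ne\sigma_x}\Big(-\frac{\varepsilon_x}{y_x}\Big)\tau^j_{\tilde\sigma}
=N_\sigma\sum_{\tilde\sigma}\prod_{\tilde\sigma_x=-1}\Big(-\frac{\varepsilon_x}{u_x}\Big)\tau^j_{\tilde\sigma}.$$
The operator $e^{K[\ell]_\infty}$ is independent of $\sigma$, and its coefficients are polynomials in $\lambda$. Apply Proposition 4(a).

*Proof for $j=0$.* Here $\mathsf W=0$. The charges of $\tau^0_\sigma$ differ by $b_+-b_-$. A fixed charge component therefore comes from $\Theta^{(0)}_k$ with $k=k_*+b_-$, where the integer $k_*$ is independent of $\sigma$.

Apart from shifting charges, this operator multiplies $\tau^0_\sigma$ by $\theta_k(\phi)$, where
$$\phi(w)=\varphi(w)+\kappa\sum_{x\in B}\sigma_x\log(\lambda+w-x),\qquad\varphi(w)=(T'-T'')(\lambda+w).$$
By (8),
$$\hat\phi_0=\hat\varphi_0+\kappa\sum_x\sigma_x\log(-py_x),\qquad\hat\phi_m=\hat\varphi_m-\frac\kappa m\sum_x\sigma_xy_x^{-m}.$$
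Use $(T'-T'')(x)=\hat\varphi_0+\sum_m\hat\varphi_m(y_x^m+y_x^{-m})$. The $T$-dependent factor of $\theta_k(\phi)\tau^0_\sigma$ is then the exponential of
$$\langle T'+T'',A\rangle+\frac12\sum_x(T'+T'')(x)+\Big(k_*+\frac b2\Big)\hat\varphi_0+\frac1{2\kappa}\sum_mm\hat\varphi_m^2+\frac12\sum_{x,m}\hat\varphi_m(u_x^m-u_x^{-m}).$$
This factor is good. The remaining factor is $M^\kappa$, where
$$M=d_{S'}d_{S''}\;p^{k^2}(-p)^{k(b_+-b_-)}\prod_x\rho_xu_x^k\prod_{x<x'}(1-y_x^{-1}y_{x'}^{-1})^{-\sigma_x\sigma_{x'}}.$$

Insert (13), and use $x'-x=p(y_{x'}-y_x)(1-y_x^{-1}y_{x'}^{-1})$. A pair $x<x'$ with equal signs contributes $p(y_{x'}-y_x)$. A pair with opposite signs contributes $1-y_x^{-1}y_{x'}^{-1}$. In all four cases the contribution is
$$p^{(1+\sigma_x\sigma_{x'})/2}\;\sigma_{x'}\,(u_{x'}-u_x)\;u_x^{(\sigma_{x'}-1)/2}\,u_{x'}^{(\sigma_x-1)/2}.$$
We also have
$$\prod_{x<x'}\sigma_{x'}=(-1)^{bb_-}\prod_{\sigma_x=-1}(-\varepsilon_x),\qquad k(k+b_+-b_-)=k_*^2+k_*b+b_+b_-.$$
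Multiplying, we obtain
$$M=c_{A,B}\,(-1)^{bk_*}\,p^{\binom b2+k_*^2+k_*b}\;N_\sigma\prod_xu_x^{k_*}\prod_{x<x'}(u_{x'}-u_x).$$
Finally,
$$(u_{x'}-u_x)^{-1}=\frac{p\,(1-u_x^{-1}u_{x'}^{-1})}{x'-x}$$
is good. So $(M/N_\sigma)^\kappa$ is good for either sign of $\kappa$. ∎

Since $\sum_j\kappa_j=2-2h$, the factors $N_\sigma^{\kappa_j}$ multiply to $N_\sigma^{2-2h}$. The sign $(-1)^{(1-h)k_0}$ in $\Theta$ cancels the resulting sign from (14), up to a constant, because $k_0=k_*+b_-$. Without the odd factor, the term indexed by $\sigma$ is thus $\prod_x(u_x-u_x^{-1})^{h-1}$ times a good function.

It remains to include the odd factor $e^{\langle\eta',S'\rangle+\langle\eta'',S''\rangle}$. Put $R_x=p(u_x-u_x^{-1})$. A product of two odd elements has square zero, so this factor equals
$$e^{\langle\eta'+\eta'',A\rangle}\prod_{x\in B}\prod_{i=1}^h\Big(1+\big(s^i(x)+\gamma^i(x)/R_x\big)\big(\bar s^i(x)+\bar\gamma^i(x)R_x\big)\Big).$$
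The series $\eta'+\eta''=2\sum_i(s^i\bar s^i+\gamma^i\bar\gamma^i)$ is independent of $\lambda$. Hence the odd factor is $\prod_x(u_x-u_x^{-1})^{-h}$ times a good function.

Altogether, the term indexed by $\sigma$ is a good function divided by $\prod_x(u_x-u_x^{-1})$. For each integer $m$,
$$\sum_{\sigma_x=\pm1}\frac{u_x^m}{u_x-u_x^{-1}}=\frac{y_x^m-y_x^{-m}}{y_x-y_x^{-1}}$$
is a polynomial in $y_x+y_x^{-1}=(x-\lambda)/p$. So the sum over $\sigma$ is regular. ∎

## 6. Proof of Theorem 1 in general

Write $\Psi=\tau(f',s',\bar s')\otimes\tau(f'',s'',\bar s'')$, so that $\mathcal H=\Theta\Psi$. Let $v\in\mathcal R$. Apply (12) with $v$ to the first factor and with $v^*$ to the second. Both are expanded at $z=0$, and the sums converge $\lambda^{-1}$-adically at each order in $p$. We get
$$(\delta'_v+\delta''_{v^*})\Psi=-(\mathcal O_0+c_1)\Psi,\qquad\mathcal O=\mathbf L\{v\}+\mathbf J\{vf'/z\}.$$
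Here $c_1=\operatorname{Res}(\varphi+\varphi^*)$, with
$$\varphi=v\Big(\frac{\chi (f')^2}{2z^2}+\frac{\eta'}z\Big).$$
By (7), $c_1$ is regular.

Proposition 4(b) and (c) give $\Theta\,\mathcal O_0=\mathcal O_\infty\Theta-\mathsf d_v\Theta-c_2\Theta$, with $c_2\in\mathbb C[\lambda,p]$. Therefore
$$\Theta\,(\delta'_v+\delta''_{v^*}+\mathsf d_v)\Psi=(\mathsf d_v-\mathcal O_\infty+c_2-c_1)\,\mathcal H.\tag{15}$$
Expansions at $z=\infty$ have coefficients polynomial in $\lambda$. So the operator on the right preserves regularity. It does not lower the degree in $(f,g)$.

On the left, $\Psi$ is differentiated in the direction
$$\delta f'=\mathsf Vf'-v,\qquad\delta\bar s'=\mathsf V\bar s',\qquad\delta s'=(\mathsf V+v_z)s',\qquad\text{where }\mathsf V=v\partial_z+\mathsf d_v,\tag{16}$$
and in the conjugate direction on the second factor. We have
$$\mathsf V=v_0(\partial_z+\partial_\lambda)+v_1(w\partial_z+p\partial_p)+v_2R\partial_z.$$
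The three derivations appearing here send $R$ to $0$, $R$ and $w$ respectively. Also $\partial_z\mathcal R\subset R^{-1}\mathcal R$. It follows that $\mathsf V$ preserves $\mathcal R$, and that $\mathsf V+v_z$ preserves $R^{-1}\mathcal R$.

By (3), the series $f'$ and $\bar s'$ are generic combinations of the $\mathbb C[\lambda,p]$-basis $z^l,\ z^lR$ of $\mathcal R$. Likewise $s'$ is a generic combination of the basis $z^l,\ z^l/R$ of $R^{-1}\mathcal R$. The double-primed series are their conjugates. So (16) is a vector field $\mathcal X_v$ in the coefficients of $f,g,s,\gamma,\bar s,\bar\gamma$, defined over $\mathbb C[\lambda,p]$. It commutes with $\Theta$, and the left side of (15) is $\mathcal X_v\mathcal H$.

For $v=z^l$ the constant part of $\mathcal X_v$ is $-\partial/\partial f_l$. For $v=z^lR$ it is $-\partial/\partial g_l$. The remaining part is linear, and it preserves both regularity and the degree in $(f,g)$.

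Thus (15) expresses each of $\partial\mathcal H/\partial f_l$ and $\partial\mathcal H/\partial g_l$ as an operator applied to $\mathcal H$. This operator preserves regularity and does not lower the degree in $(f,g)$. If $\mathcal H$ is regular in all degrees up to $N$, it is therefore regular in degree $N+1$. Degree $0$ is Section 5. This proves Theorem 1. ∎

## 7. Proof of Theorem 2, and examples

Add points with trivial isotropy so that $a_r=1$ and $\kappa\ne0$. In $\mathcal H$, set $g=\gamma=\bar\gamma=0$ and $T'=T''$. Take the component with charges $(0,0)$ for $j<r$ and $(1,-1)$ for $j=r$. The term $Q^{k^2}\mathcal D^{[-k]}\otimes\mathcal D^{[k]}$ contributes to it through
$$(-1)^{(1-h)k}\;\Theta^{(0)}_k\otimes\dots\otimes\Theta^{(r-1)}_k\otimes\Theta^{(r)}_{k+1}.$$
At $T'=T''$ this tensor product is a series in Hirota derivatives. **Define $P_k(D)$ to be its coefficient of $p\lambda^{-2}$**, without the sign. Theorem 1 gives
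$$\sum_{k\in\mathbb Z}(-1)^{(1-h)k}Q^{k^2}P_k(D)\,\mathcal D^{[-k]}\cdot\mathcal D^{[k]}=0.$$

Give $p$ and $\lambda$ weight $1$. By (1) and (2), the operator $\Theta^{(j)}_{k_j}$ on charges $(-k,k)$ has weight $\kappa_jk_j(k_j-2k)/a_j$. These weights add up to $1-\chi k^2$. So $P_k$ has weight $2-\chi k^2$.

For $k=0$ we have $\Theta^{(j)}_0=1+O(p^2)$ and
$$\Theta^{(r)}_1=p\,\mathsf e\,\exp\Big(-\sum_{l\ge1}\lambda^{-l}D_l/l\Big)+O(p^3).$$
Hence $P_0=\frac12(D_1^2-D_2)$, and
$$P_0(D)\,\mathcal D\cdot\mathcal D=\mathcal D^2\,\frac{\partial^2\log\mathcal D}{(\partial t^1_0)^2}.$$
This proves (4).

If $X$ has no orbifold points, take $r=1$ and $\kappa=\chi-1$. The fields $\Phi'-\Phi''$ for $j=0$ and $j=1$ become $\kappa\phi$ and $\phi$, with $\phi$ as in Theorem 2. Substitution in (2) gives (5).

Finally, write $\log\mathcal D=\sum_dQ^d\mathcal F_d$. For $d>0$ the divisor equation reads
$$\frac{\partial\mathcal F_d}{\partial t^1_0}=(d+\mathcal N)\mathcal F_d,\qquad\mathcal N=\sum_{l\ge0}t^0_{l+1}\frac\partial{\partial t^1_l}.$$
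The right side of (4) is divisible by $Q$. So (4) expresses $(d+\mathcal N)^2\mathcal F_d$ through $\mathcal F_0,\dots,\mathcal F_{d-1}$. The operator $d+\mathcal N$ is invertible, because $\mathcal N$ raises the degree in $t^0_1,t^0_2,\dots$. This determines every $\mathcal F_d$. ∎

**The elliptic curve.** For $\chi=0$, formula (5) gives $P_k=0$ for $k>0$. For $k\ge1$, the polynomial $P_{-k}$ is the coefficient of $p^{2k}\lambda^{-2}$ in
$$\Big(\frac{\lambda+\varrho}2\Big)^{2k}\Big(\frac{D_1^2}{2\varrho^2}-\frac{\lambda D_2}{2\varrho^3}\Big),\qquad\varrho=\sqrt{\lambda^2-4p^2}.$$
The substitution $\lambda=p(y+y^{-1})$ evaluates this coefficient as $D_1^2-2kD_2$, which gives (6).

At the origin, (6) specializes to an identity of quasimodular forms:
$$\vartheta\,\dot G-4\,\dot\vartheta\,G-\tfrac23\,\ddot\vartheta=0,\qquad\vartheta=\sum_{k\in\mathbb Z}Q^{k^2},\qquad G=-\frac1{24}+\sum_{n\ge1}\frac{nQ^n}{1-Q^n}.$$
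The dot denotes $Q\,d/dQ$.

**Solitons.** The equations of a smooth curve of genus $h$ have multi-soliton solutions of every order. Take $r=1$, $a_1=1$ and $g=\gamma=\bar\gamma=0$. For a finite ordered set $\Sigma\subset\mathbb C$ and arbitrary constants $c_x$, put
$$\tau_n=\sum_{S\subset\Sigma,\ |S|=n}\ \prod_{x<x'\text{ in }S}(x'-x)^{2-2h}\prod_{x\in S}c_xe^{\xi(x)}.$$
Then $\tau=\sum_n\tau_n\,|n\rangle\otimes|n\rangle$ makes $\Theta(\tau\otimes\tau)$ regular.

To see this, replace $d_S$ by the Vandermonde product and $\pi_l(S)$ by $\sum_{x\in S}x^l$. Take $\tau^1_S=d_S\exp(\sum_l T_{1,l}\pi_l(S))|n\rangle$. Formula (13) still holds, and Lemma 6 follows from the residue computation at the start of its proof. The product of the constants $c_x$ over $S'$ and $S''$ is independent of $\sigma$. So the argument of Section 5 applies unchanged.
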